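\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\MD}{\mathcal{M}_{\mathrm{Dol}}}
\newcommand{\MB}{\mathcal{M}_{B}}
\newcommand{\Hit}{\omega_{\mathrm{Hit}}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Hitchin fibrations and the uniqueness of Hitchin's metric]{Hitchin fibrations, special K\"ahler geometry, \\ and the uniqueness of Hitchin's metric}
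\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complete hyper-K\"ahler metrics by means of Lagrangian fibrations. On the moduli space of Higgs bundles of coprime rank and degree, with its holomorphic symplectic form, we prove that Hitchin's metric is the only complete hyper-K\"ahler metric in its cohomology class, up to the Hamiltonian flows of the Hitchin system. Nothing is assumed about symmetry, curvature, or asymptotics. For $\mathrm{SL}_r$ this classifies all complete hyper-K\"ahler metrics with the given symplectic form, and shows that the non-abelian Hodge diffeomorphism is determined by the Dolbeault side. Uniqueness also holds for every nonsingular conical Lagrangian fibration over an affine space, and for its equivariant deformations.

The proof compares two metrics by a Monge--Amp\`ere energy along the fibers. This energy is a plurisubharmonic function on the base, and completeness forces it to be constant.
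\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Hyper-K\"ahler metrics}
All varieties below are complex, and all manifolds are connected.

Let $X$ be a complex manifold with a holomorphic symplectic form $\sigma$. We call a K\"ahler form $\omega$ on $X$ a \emph{$\sigma$-hyper-K\"ahler metric} if there is a hyper-K\"ahler structure $(I,J,K)$, with $I$ the given complex structure, whose K\"ahler forms satisfy
\[
\omega_I=\omega, \qquad \omega_J+i\omega_K=\sigma .
\]
If $X$ is compact, a cohomology class contains at most one such metric, by Calabi's theorem \cite{Ca}. For complete metrics on noncompact manifolds this fails already on $(\BC^2,dz_1\wedge dz_2)$, which carries the Taub--NUT metrics as well as the flat ones \cite{Le}.

We show in this paper that uniqueness is restored when $X$ is the total space of a Hitchin fibration. Completeness is the only condition needed at infinity.

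\subsection{Hitchin's metric}\label{sec0.2}
Fix a nonsingular projective curve $C$ of genus $g\geq 2$, and coprime integers $r\geq 2$ and $d$. Let $\MD$ be the moduli space of stable Higgs bundles of rank $r$ and degree $d$ for the group $\mathrm{GL}_r$ or $\mathrm{SL}_r$. In the second case the determinant is fixed and the Higgs field has trace zero. This nonsingular variety has an algebraic symplectic form $\sigma$, and the \emph{Hitchin fibration}
\[
\pi:\MD\to\Lambda=\bigoplus_k H^0(C,\Omega_C^{\otimes k})
\]
is projective and Lagrangian \cite{Hi2,Ni}. Here $k$ runs from $1$ to $r$ for $\mathrm{GL}_r$, and from $2$ to $r$ for $\mathrm{SL}_r$. Scaling the Higgs field defines a $\BC^*$-action for which $\sigma$ has weight $1$.

The self-duality equations produce a complete, circle-invariant $\sigma$-hyper-K\"ahler metric $\Hit$ on $\MD$, once $\sigma$ is suitably normalized. In the complex structure $J$ the manifold becomes the twisted character variety $\MB$; see \cite{Hi1,Si,HT,BB}. This is the non-abelian Hodge diffeomorphism.

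Its effect on cohomology is the subject of the P=W conjecture \cite{dCHM}. De~Cataldo, Maulik, and Shen proved the conjecture in genus $2$ by comparing $\MD$ with compact hyper-K\"ahler manifolds \cite{dCMS}. The general case was settled in \cite{MS,HMMS,MSY}; see \cite{Su} for other groups. Thus the Hitchin fibration knows the weight filtration of $\MB$. One may ask whether it knows the hyper-K\"ahler rotation itself, as it would by Calabi's theorem if $\MD$ were compact. Related expectations underlie the construction of Gaiotto--Moore--Neitzke \cite{GMN} and the work on the asymptotics of $\Hit$ in \cite{MSWW,Fre}.

There is one evident way to change the metric. For a holomorphic function $F$ on $\Lambda$, let $\tau_F$ be the time-one flow of the Hamiltonian vector field of $F\circ\pi$. It translates the fibers of $\pi$ and preserves $\sigma$. Our main result says that there is no other way.

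\begin{thm}\label{thmA}
Let $\omega$ be a complete $\sigma$-hyper-K\"ahler metric on $\MD$ with $[\omega]=[\Hit]$ in $H^2(\MD,\BR)$. Then $\omega=\tau_F^*\Hit$ for a holomorphic function $F$ on $\Lambda$.
\end{thm}

For $\mathrm{SL}_r$ the condition on the class can be dropped. Given $a>0$, let $\omega_a$ be $a$ times the pullback of $\Hit$ by $a^{-1}\in\BC^*$. This is a complete $\sigma$-hyper-K\"ahler metric homothetic to $\Hit$. We write $\CO(\Lambda)$ for the space of entire functions on $\Lambda$.

\begin{thm}\label{thmB}
For $\mathrm{SL}_r$, the assignment $(a,F)\mapsto\tau_F^*\omega_a$ is a bijection from $\BR_{>0}\times(\CO(\Lambda)/\BC)$ onto the set of complete $\sigma$-hyper-K\"ahler metrics on $\MD$. The circle-invariant ones are exactly the $\omega_a$.
\end{thm}

In particular, $\Hit$ is singled out by the symplectic variety $\MD$, its $\BC^*$-action, and a cohomology class, with no reference to the self-duality equations. So is the Betti complex structure $J$. Without the circle action we still have the following.

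\begin{cor}\label{corC}
For $\mathrm{SL}_r$, let $(I,J',K')$ be the complex structures of any complete $\sigma$-hyper-K\"ahler metric on $\MD$. Then $(\MD,J')$ is biholomorphic to $\MB$ by a map isotopic to the non-abelian Hodge diffeomorphism.
\end{cor}

\subsection{Conical Lagrangian fibrations}\label{sec0.3}
Theorem \ref{thmA} is a special case of a statement about integrable systems. By a \emph{Lagrangian fibration} we shall mean a projective surjective morphism with connected fibers
\[
\pi:X\to B=\BC^n,
\]
where $X$ is a nonsingular quasi-projective variety of dimension $2n$ with an algebraic symplectic form $\sigma$, and the smooth fibers are Lagrangian. It is \emph{conical} if it is equivariant for $\BC^*$-actions under which $\sigma$ and the coordinates of $B$ have positive weights. A weaker notion, that of an \emph{asymptotically conical} fibration, is given in Definition \ref{defAC}.

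\begin{thm}\label{thmD}
Let $\pi:X\to B$ be an asymptotically conical Lagrangian fibration. If $\omega$ and $\omega'$ are cohomologous complete $\sigma$-hyper-K\"ahler metrics on $X$, then $\omega'=\tau_F^*\omega$ for a holomorphic function $F$ on $B$.
\end{thm}

By Section \ref{sec1.5}, the theorem applies to the following spaces.
\begin{enumerate}
\item[(a)] Moduli spaces of parabolic Higgs bundles on $C$ with full flags, generic weights, and any fixed eigenvalues of the residues.
\item[(b)] The complement, in a rational elliptic surface, of a singular fiber with finite monodromy. These surfaces carry Hein's ALG metrics \cite{He1}.
\item[(c)] The cotangent bundle of an abelian variety. Every K\"ahler class here contains a flat $\sigma$-hyper-K\"ahler metric, so all the complete ones are flat.
\end{enumerate}

The earlier uniqueness theorems known to us prescribe the geometry at infinity. This is so for asymptotically conical metrics \cite{Kr,CH} and for metrics on $\BC^n$ with a given tangent cone \cite{Sz}. The results closest to ours concern gravitational instantons with an elliptic fibration \cite{CC,CVZ,CJL}, where the metric is required to approach a model. Uniqueness up to fiberwise translations appears in that setting in \cite{CJL}. Case (c) may be compared with the Liouville theorems of \cite{He2,LLZ}. These treat general Ricci-flat K\"ahler metrics, but assume uniform equivalence to a product metric.

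\begin{rmk}
The hyper-K\"ahler condition in Theorem \ref{thmA} cannot be weakened to the Monge--Amp\`ere equation. For $\mathrm{GL}_r$, the trace of the Higgs field splits off a flat factor $\BC^g$. Putting a Taub--NUT metric on a summand $\BC^2$ gives a new complete Ricci-flat K\"ahler metric with the same class and volume form. The result is also global in nature. By \cite{Fe,Ka}, every real analytic K\"ahler metric on the moduli space $\CN$ of stable bundles extends to a circle-invariant $\sigma$-hyper-K\"ahler metric on a neighborhood of $\CN$ in $\MD$.

We always keep $\sigma$ fixed. We do not treat singular moduli spaces or general irregular Higgs bundles, and we prove no existence theorem.
\end{rmk}

\subsection{Idea of the proof}
For a hyper-K\"ahler metric, the differential of a Hamiltonian and its vector field have the same length. The metric across the fibers of $\pi$ is therefore dual to the metric along them. Suitable fiber averages of both are cohomological, and give the special K\"ahler metric of the base \cite{Fr,Hi3}.

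We use this in two ways. After a translation, two metrics differ by $dd^c$ of a function, and we may form the Monge--Amp\`ere energy of their midpoint on each fiber. Since inversion of Hermitian matrices is convex, we obtain a plurisubharmonic function $f$ on $B$. It is constant only when the metrics agree.

To bound $f$ we must control an arbitrary complete metric at infinity. A function which is Lipschitz for some K\"ahler metric on a torus is close to a constant on most of the torus, with bounds depending only on the K\"ahler class. Hence a geodesic ball in $X$ is, in measure, almost a union of fibers. The fiber averages then become averages over balls, and the mean value inequality turns them into pointwise estimates. These are sharp enough to show that $f$ grows more slowly than any multiple of the logarithm along general $\BC^*$-orbits, so $f$ is constant.

\subsection{Outline of paper}
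Section 1 contains the fiber integrals, the $dd^c$-lemma up to translation, and the examples. In Section 2 we construct $f$ and bound it by an entropy. Section 3 proves the growth estimate for Hamiltonians, and is the only place where completeness enters. We deduce the main theorems in Section 4.

\section{Lagrangian fibrations}

\subsection{Overview}
We fix a Lagrangian fibration $\pi:X\to B$ as in Section \ref{sec0.3}, with linear coordinates $u_1,\dots,u_n$ on $B$. Let $B^\circ\subset B$ be the set of regular values and $X_b=\pi^{-1}(b)$. We first isolate the part of the hyper-K\"ahler condition that the proof needs, and then describe the hypothesis of Theorem \ref{thmD}.

We put $dd^c=\frac i2\partial\bar\partial$. A real $(1,1)$-form $\frac i2\sum a_{j\bar k}\,dz_j\wedge d\bar z_k$ is identified with the Hermitian form $v\mapsto\sum a_{j\bar k}v_j\bar v_k$. If $h$ is a positive Hermitian form, $h^\vee$ denotes the induced form on the dual space. From now on $c$ and $C$ denote positive constants which may change from line to line.

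\subsection{Adapted metrics}
A holomorphic $1$-form $\xi$ on $B$ determines a holomorphic vector field $V_\xi$ on $X$ by
\[
\iota_{V_\xi}\sigma=\pi^*\xi .
\]
These vector fields commute, are tangent to the fibers, and are complete. We write $V_i=V_{du_i}$. For $b\in B^\circ$ the fiber $X_b$ is a torus, and $\xi\mapsto V_\xi$ identifies $T_b^*B$ with its Lie algebra. Let $m_b$ be the translation-invariant probability measure on $X_b$.

Let $\eta$ be a K\"ahler form on $X$, and let $b\in B^\circ$. At each point of $X_b$ we have Hermitian forms on $T_b^*B$ and $T_bB$,
\[
h_\eta(\xi)=|V_\xi|^2_\eta,\qquad q_\eta(a)=\min\{|v|_\eta^2: d\pi(v)=a\}.
\]
The minimum is attained only at the \emph{horizontal lift} of $a$, the lift orthogonal to the fiber. Note that $|\pi^*\xi|^2_\eta=q_\eta^\vee(\xi)$. Determinants of these forms are taken in the bases $du_i$ and $\partial/\partial u_i$.

\begin{defn}
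A K\"ahler form $\omega$ on $X$ is \emph{adapted} if $|\pi^*\xi|_\omega=|V_\xi|_\omega$ for all $\xi$. Equivalently, $q_\omega=h_\omega^\vee$ over $B^\circ$.
\end{defn}

\begin{lem}\label{lem1.2}
\leavevmode
\begin{enumerate}
\item[(a)] A $\sigma$-hyper-K\"ahler metric is adapted, and $\sigma$ vanishes on its horizontal spaces.
\item[(b)] Adapted metrics are Ricci-flat and all have the same Riemannian measure $m$. With $\nu=\pi_*m$, we have $m=\int_{B^\circ}m_b\,d\nu(b)$.
\end{enumerate}
\end{lem}

\begin{proof}
For a $\sigma$-hyper-K\"ahler metric, the map $v\mapsto\iota_v\sigma$ is an isometry, so the metric is adapted. This isometry sends the vertical space $W$ onto the annihilator of $W$. It therefore sends $W^\perp$ onto the annihilator of $W^\perp$, which proves (a).

For (b), consider the frame formed by the $V_i$ and the horizontal lifts of the $\partial/\partial u_i$. The form $\sigma^n/n!$ takes the value $\pm1$ on it, and its Gram determinant is $\det h_\omega\cdot\det q_\omega=1$. Thus $\sigma^n/n!$ has norm $1$ over $B^\circ$, and hence everywhere. So $\omega$ is Ricci-flat. Choose local coordinates $(u,z)$ with $V_i=\partial/\partial z_i$. In them the Riemannian measure is Lebesgue measure, which gives the remaining claims.
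\end{proof}

\subsection{Fiber integrals}\label{sec1.3}
Fix a class $\kappa\in H^2(X,\BR)$ containing a K\"ahler form, and let $\vv=\int_{X_b}\kappa^n$. For $b\in B^\circ$, the class $\kappa|_{X_b}$ contains a unique flat K\"ahler form. We denote its diameter by $\delta(b)$, and we set
\[
H_b(\xi)=\|\xi\|_b^2=|V_\xi|^2_{\mathrm{flat}} .
\]
The dual form $H^\vee$ is the special K\"ahler metric of $B^\circ$. A K\"ahler form $\eta\in\kappa$ defines a probability measure $\mu_b^\eta=\vv^{-1}\eta^n|_{X_b}$, and
\begin{equation}\label{density}
\mu_b^\eta=\frac{\det h_\eta}{\det H_b}\;m_b .
\end{equation}

\begin{lem}\label{lem1.3}
For every K\"ahler form $\eta\in\kappa$ and $b\in B^\circ$, we have
\begin{align}
\int_{X_b}h_\eta\,dm_b&=H_b, \label{int1}\\
\int_{X_b}h_\eta^\vee\,d\mu_b^\eta&=H_b^\vee, \label{int2}\\
\int_{X_b}q_\eta\,d\mu_b^\eta&=\frac{1}{(n+1)\vv}\,\pi_*(\eta^{n+1})_b . \label{int3}
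\end{align}
\end{lem}

\begin{proof}
The average of the translates of $\eta|_{X_b}$ is the flat form in its class. This is (\ref{int1}). A vector $a\in T_bB$ defines a holomorphic $1$-form $\alpha$ on $X_b$ by $\alpha(V_\xi)=\xi(a)$. On $X_b$ we have
\[
h_\eta^\vee(a)\,\eta^n=|\alpha|_\eta^2\,\eta^n=n\,\tfrac i2\,\alpha\wedge\bar\alpha\wedge\eta^{n-1}.
\]
The integral of the last form depends only on the class of $\eta|_{X_b}$, which gives (\ref{int2}). To obtain (\ref{int3}), write $\eta$ as the sum of its vertical and horizontal parts and expand $\eta^{n+1}$.
\end{proof}

\begin{cor}\label{cor1.4}
Let $\omega\in\kappa$ be adapted.
\begin{enumerate}
\item[(a)] We have $\int_{X_b}|\pi^*\xi|^2_\omega\,dm_b=\|\xi\|_b^2$.
\item[(b)] Let $\ell$ be a $1$-Lipschitz function on $(X,\omega)$. Along a path in $B^\circ$, the function $b\mapsto\int\ell\,d\mu_b^\omega$ changes by at most the $H^\vee$-length of the path.
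\end{enumerate}
\end{cor}

\begin{proof}
Part (a) is (\ref{int1}). The horizontal spaces are symplectically orthogonal to the fibers and $\omega$ is closed. So horizontal transport along a path $\gamma$ preserves the restriction of $\omega$ to the fibers, and with it the measures $\mu_b^\omega$. By (\ref{int2}), the mean square speed of the horizontal lifts of $\gamma$ is $H^\vee(\dot\gamma)$. Part (b) follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Translations}
Let $\tau_\xi$ be the time-one flow of $V_\xi$, so that $\tau_F=\tau_{dF}$. It commutes with $\pi$ and preserves all the $V_i$. Hence it pulls adapted metrics back to adapted metrics, even if $\xi$ is not closed. We have
\begin{equation}\label{transl}
\tau_{\xi+\xi'}=\tau_\xi\circ\tau_{\xi'},\qquad \tau_\xi^*\sigma=\sigma+\pi^*d\xi .
\end{equation}
The $dd^c$-lemma fails on $X$, but translations account for the failure. This rests on Matsushita's isomorphism $R^1\pi_*\CO_X\cong\Omega^1_B$ \cite{Ma,Sc}. We include its proof, since we need the explicit map.

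\begin{prop}\label{prop1.5}
Let $\omega,\omega'\in\kappa$ be K\"ahler forms. There are a holomorphic $1$-form $\xi$ on $B$ and a smooth real function $\varphi$ on $X$ with
\[
\omega'=\tau_\xi^*\omega+dd^c\varphi .
\]
If $H^1(X,\BR)=0$, then $\tau_\xi^*\omega=\omega$ holds only for $\xi=0$.
\end{prop}

\begin{proof}
Using Dolbeault representatives, define maps of analytic sheaves
\begin{align*}
\Phi&:\Omega_B^1\to R^1\pi_*\CO_X, & \Phi(\xi)&=[\iota_{V_\xi}\omega],\\
\Psi&:R^1\pi_*\CO_X\to\Omega_B^1, & \Psi([\theta])&=\pi_*(\theta\wedge\sigma\wedge\omega^{n-1}).
\end{align*}
The last expression is a $\bar\partial$-closed current of type $(1,0)$, hence a holomorphic form. It vanishes for reasons of type if $\theta$ is $\bar\partial$-exact. We have
\[
n\,\iota_{V_\xi}\omega\wedge\sigma\wedge\omega^{n-1}=\iota_{V_\xi}(\omega^n\wedge\sigma)-\omega^n\wedge\pi^*\xi,
\]
and a contraction with a vertical vector field has zero fiber integral. Thus $\Psi\circ\Phi=-\vv/n$. Since $K_X$ is trivial, Koll\'ar's theorem \cite[Theorem 2.1]{Ko} shows that $R^1\pi_*\CO_X$ is torsion-free. Its rank is $n$, so the split injection $\Phi$ is an isomorphism. As $B$ is Stein, we get
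\[
\Phi:H^0(B,\Omega_B^1)\xrightarrow{\ \simeq\ }H^1(X,\CO_X).
\]

By Cartan's formula,
\[
\tau_\xi^*\omega-\omega=d(\theta_\xi+\bar\theta_\xi),\qquad \theta_\xi=\int_0^1\tau_{s\xi}^*(\iota_{V_\xi}\omega)\,ds .
\]
Translations act trivially on $R^1\pi_*\CO_X$ over $B^\circ$, hence over $B$. So $[\theta_\xi]=\Phi(\xi)$.

Now write $\omega'-\omega=d(\theta+\bar\theta)$ with $\theta$ of type $(0,1)$. Then $\bar\partial\theta=0$. Choose $\xi$ with $\Phi(\xi)=[\theta]$, so that $\theta-\theta_\xi=\bar\partial k$ for a function $k$. We obtain $\omega'-\tau_\xi^*\omega=\partial\bar\partial(k-\bar k)$, as required.

Finally, if $\tau_\xi^*\omega=\omega$ then $\theta_\xi+\bar\theta_\xi$ is closed. When $H^1(X,\BR)=0$ it is exact. Then $\Phi(\xi)=0$, and $\xi=0$.
\end{proof}

\subsection{Asymptotically conical fibrations}\label{sec1.5}
Given positive integers $w_1,\dots,w_n\geq w$, we let $t\in\BC$ act on $B$ by $u_i\mapsto t^{w_i}u_i$, and we set
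\[
\Delta_i=\frac{w_i}{w}\geq1,\qquad \lambda=\sum_i(\Delta_i-1),\qquad \rho=1+\sum_i|u_i|^{1/\Delta_i}.
\]

\begin{defn}\label{defAC}
The fibration $\pi$ is \emph{asymptotically conical} if the following hold for some choice of coordinates and weights.
\begin{enumerate}
\item[(A1)] There is $C$ with $\|du_i\|_b\leq C\rho(b)^{\Delta_i-1}$ for all $i$ and all $b\in B^\circ$.
\item[(A2)] For each $b$ in a dense subset of $B\setminus\{0\}$, there are $c,C$ such that for all $|t|\geq C$,
\[
t\cdot b\in B^\circ,\qquad \det H_{t\cdot b}\geq c\,\rho(t\cdot b)^{2\lambda},\qquad \delta(t\cdot b)\leq C .
\]
\end{enumerate}
\end{defn}

These conditions do not depend on $\kappa$. Indeed, two K\"ahler classes give locally constant alternating forms on $H_1(X_b,\BR)$. The eigenvalues of one flat metric with respect to the other are therefore independent of $b$.

A \emph{conical family} consists of a nonsingular quasi-projective variety $\CX$ and a projective $\BC^*$-equivariant morphism $\CX\to B\times S$, where $B$ and $S$ are vector spaces with positive weights. We require that $\CX\to S$ be smooth, with a relative algebraic symplectic form of weight $w>0$ which makes each member $\CX_s\to B$ a Lagrangian fibration. The case $S=0$ is that of a conical fibration.

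\begin{prop}\label{prop1.7}
The following fibrations are asymptotically conical.
\begin{enumerate}
\item[(a)] Any member of a conical family.
\item[(b)] The complement of the fiber over $\infty$ in a relatively minimal rational elliptic surface with a section, when this fiber is singular with finite monodromy.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $w_i$ be the weights of $B$, and let $U\subset B\times S$ be the set of regular values. We use the class of a K\"ahler form on $\CX$. The $V_i$ are holomorphic on $\CX$, so by (\ref{int1}) and properness the functions $\|du_i\|$ are bounded on bounded subsets of $U$. An element $t\in\BC^*$ acts trivially on $H^2(\CX,\BR)$, and $t^*V_i=t^{w_i-w}V_i$. Hence for $y\in U$,
\[
\|du_i\|_{t\cdot y}=|t|^{w_i-w}\|du_i\|_y,\qquad \det H_{t\cdot y}=|t|^{2w\lambda}\det H_y,\qquad \delta(t\cdot y)=\delta(y).
\]
Letting $t\to0$ shows that $w_i\geq w$. Fix $s\in S$. For $t=\rho(b)^{1/w}$, the points $t^{-1}\cdot(b,s)$ stay in a bounded set, and (A1) follows. If $(b,0)\in U$, then $t^{-1}\cdot(t\cdot b,s)$ tends to $(b,0)$ as $t\to\infty$, and (A2) follows.

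(b) Let $y=1/u$, and let $e\leq10$ be the Euler number of the fiber over $y=0$. Near this fiber $\sigma=(dy/y)\wedge\alpha$, where $\alpha$ is the invariant differential of a minimal Weierstrass equation. The discriminant of the equation vanishes to order $e$, and the $j$-invariant is bounded. So $\delta$ is bounded near $y=0$, and the $L^2$-norm of $\alpha$ is comparable to $|y|^{-e/12}$. Thus $\|du\|$ is comparable to $|u|^{1-e/12}$ for large $u$. It is bounded on bounded sets by (\ref{int1}). We take $w_1=12$ and $w=e$.
\end{proof}

The Hitchin fibration is conical, as is the projection $T^*A\to H^0(A,\Omega_A^1)$ for an abelian variety $A$. The moduli spaces of parabolic Higgs bundles with full flags and generic weights form a conical family, with $S$ the space of eigenvalues of the residues; see \cite{LM}.

\section{Energy along the fibers}

\subsection{Overview}
In this section $\omega$ and $\omega'=\omega+dd^c\varphi$ are two adapted metrics in the class $\kappa$. They need not be complete, and $\pi$ need not be asymptotically conical. We attach to them a plurisubharmonic function on $B$, and we bound it in terms of the two metrics separately.

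\subsection{A plurisubharmonic function}
For $0\leq s\leq 1$, put $\eta_s=\omega+s\,dd^c\varphi$. For $b\in B^\circ$ let
\[
E_s(b)=\frac{1}{(n+1)\vv}\sum_{j=0}^n\int_{X_b}s\varphi\;\eta_s^j\wedge\omega^{n-j}
\]
be the Monge--Amp\`ere energy of $s\varphi$ on the fiber. We define
\[
f=E_{1/2}-\tfrac12E_1 .
\]

\begin{thm}\label{thm2.1}
The function $f$ extends to a locally bounded plurisubharmonic function on $B$. If it is constant on $B^\circ$, then $\omega=\omega'$.
\end{thm}

\begin{proof}
Fiber integration commutes with $dd^c$, so on $B^\circ$ we have
\[
dd^cE_s=\frac{1}{(n+1)\vv}\,\pi_*(\eta_s^{n+1}-\omega^{n+1}).
\]
Since $\omega$ is adapted, (\ref{int2}) and (\ref{int3}) give $\pi_*(\omega^{n+1})=(n+1)\vv H^\vee$. Applying the same two formulas to $\eta_s$, we find
\begin{equation}\label{ddcE}
dd^cE_s=\int_{X_b}\big(q_{\eta_s}-h_{\eta_s}^\vee\big)\,d\mu_b^{\eta_s}.
\end{equation}
As $\omega'$ is adapted, $E_1$ is pluriharmonic. For the midpoint $\eta=\eta_{1/2}$ we have, at every point,
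\begin{equation}\label{convex}
q_\eta\;\geq\;\frac{q_\omega+q_{\omega'}}2\;=\;\frac{h_\omega^\vee+h_{\omega'}^\vee}2\;\geq\;\Big(\frac{h_\omega+h_{\omega'}}2\Big)^{\!\vee}=h_\eta^\vee .
\end{equation}
The first inequality holds because $q$ is defined as a minimum. It is an equality only if $\omega$ and $\omega'$ have the same horizontal lifts. The second follows by diagonalizing $h_\omega$ and $h_{\omega'}$ simultaneously and using the strict convexity of $1/x$. It is an equality only if $h_\omega=h_{\omega'}$.

By (\ref{ddcE}) and (\ref{convex}), the smooth function $f$ is plurisubharmonic on $B^\circ$. We have $|f(b)|\leq\max_{X_b}|\varphi|$, so $f$ is bounded near every point of $B$. It therefore extends across the analytic set $B\setminus B^\circ$.

If $f$ is constant, equality holds throughout (\ref{convex}). The two metrics then have the same horizontal spaces, the same $h$, and the same $q$. They agree over $B^\circ$, and so on $X$.
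\end{proof}

\subsection{K\"ahler metrics on tori}
We need two estimates which are uniform over a K\"ahler class. The first is the estimate behind Tian's $\alpha$-invariant \cite{Ti}. The second uses the fact that a function $\ell$ has bounded mean oscillation when $d\ell\wedge d^c\ell$ is dominated by a closed positive form; compare \cite{Vi}. What matters for us is the dependence on the torus.

\begin{lem}\label{lem2.2}
Let $A$ be a complex torus of dimension $n$, with a flat K\"ahler form $\eta_{\mathrm{flat}}$ of diameter $\delta$ and invariant probability measure $m_A$. Let $\eta=\eta_{\mathrm{flat}}+dd^c\psi$ be a K\"ahler form, with $\max\psi=0$. The following hold with $c,C$ depending only on $n$.
\begin{enumerate}
\item[(a)] We have $\int_A e^{-\psi/(16\delta^2)}\,dm_A\leq C$.
\item[(b)] If $\ell$ is $1$-Lipschitz for $\eta$, there is $a\in\BR$ with $\int_A e^{c|\ell-a|/\delta}\,dm_A\leq C$.
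\end{enumerate}
\end{lem}

\begin{proof}
We lift to the universal cover $\BC^n$, where $\eta_{\mathrm{flat}}=dd^c|z|^2$. Let $\mathbb B(x,s)$ denote Euclidean balls. For a periodic function $k\geq0$ and $s\geq\delta$, we have
\begin{equation}\label{periodic}
\int_{\mathbb B(x,s-\delta)}k\;\leq\;\operatorname{vol}\mathbb B(0,s)\int_Ak\,dm_A\;\leq\;\int_{\mathbb B(x,s+\delta)}k .
\end{equation}
Indeed, the middle term is the mean of $\int_{\mathbb B(y,s)}k$ over $y\in A$, and each $y$ has a lift within distance $\delta$ of $x$.

(a) We may assume $\psi(0)=0$. The function $\phi=(\psi+|z|^2)/(16\delta^2)$ is plurisubharmonic, vanishes at $0$, and is less than $1$ on $\mathbb B(0,4\delta)$. For such a function, H\"ormander's estimate \cite[Section 4.4]{Ho} gives $\int_{\mathbb B(0,2\delta)}e^{-\phi}\leq C\delta^{2n}$. Now apply (\ref{periodic}) with $s=\delta$.

(b) The Euclidean gradient satisfies $|\nabla\ell|^2\leq\tr\eta$ almost everywhere. The mean of $\tr\eta$ on $A$ is $n$, so $\int_{\mathbb B(x,4\delta)}\tr\eta\leq C\delta^{2n}$ by (\ref{periodic}). Since $\eta$ is closed and positive, Lelong's theorem \cite[Chapter III, Section 5]{De} says that $s^{2-2n}\int_{\mathbb B(x,s)}\tr\eta$ is nondecreasing in $s$. Together with Cauchy--Schwarz, this yields
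\[
\int_{\mathbb B(x,s)}|\nabla\ell|\leq C\delta\,s^{2n-1},\qquad x\in\BC^n,\quad s\leq4\delta .
\]
Under this condition, the John--Nirenberg inequality in the form \cite[Theorem 7.21]{GT} gives
\[
\int_{\mathbb B(0,2\delta)}e^{c|\ell-a|/\delta}\leq C\delta^{2n},
\]
where $a$ is the mean of $\ell$ on $\mathbb B(0,2\delta)$. We conclude again by (\ref{periodic}).
\end{proof}

\subsection{Energy and entropy}
In view of (\ref{density}), the entropy of $\mu_b^\omega$ relative to $m_b$ is
\[
\Ent_b(\omega)=\int_{X_b}\log\frac{\det h_\omega}{\det H_b}\;d\mu_b^\omega .
\]

\begin{prop}\label{prop2.3}
There is $C$, depending only on $n$, such that for all $b\in B^\circ$,
\[
f(b)\leq8\,\delta(b)^2\big(\Ent_b(\omega)+\Ent_b(\omega')+C\big).
\]
\end{prop}

\begin{proof}
On $X_b$, let $\psi$ and $\psi'$ be the potentials of $\omega$ and $\omega'$ with respect to the flat form, both with maximum $0$. Then $\varphi-(\psi'-\psi)$ is constant on $X_b$. Let $\CE$ be the Monge--Amp\`ere energy with respect to the flat form. We use two of its standard properties \cite[Chapter 10]{GZ}. The cocycle identity gives
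\[
f(b)=\CE\Big(\frac{\psi+\psi'}2\Big)-\frac{\CE(\psi)+\CE(\psi')}2,
\]
and integration by parts gives $\CE(\psi)\geq\int\psi\,d\mu_b^\omega$, and likewise for $\psi'$. The energy of a nonpositive potential is nonpositive. Therefore
\[
f(b)\leq\frac12\int(-\psi)\,d\mu_b^\omega+\frac12\int(-\psi')\,d\mu_b^{\omega'} .
\]
By Jensen's inequality, every continuous function $k$ on $X_b$ satisfies
\[
\int k\,d\mu_b^\omega\leq\Ent_b(\omega)+\log\int e^k\,dm_b .
\]
Take $k=-\psi/(16\delta(b)^2)$ and apply Lemma \ref{lem2.2}(a). The same applies to $\psi'$.
\end{proof}

\section{Growth of Hamiltonians}

\subsection{Overview and main result}
Let $\omega\in\kappa$ be a complete adapted metric. Fix a point $o\in X$. Let $\ell$ be the distance from $o$, and let $D_R=\{\ell\leq R\}$. These balls are compact, so
\[
T(R)=\max_{D_R}\,\rho\circ\pi
\]
is finite, and it is at least $1$. We show that the Hamiltonians grow no faster than the special K\"ahler metric predicts.

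\begin{thm}\label{thm3.1}
Assume \textup{(A1)}. For every $\epsilon>0$ there is $C$ such that, on all of $X$,
\[
|\pi^*du_i|_\omega\leq C\,(1+\ell)^{\Delta_i-1+\epsilon},\qquad i=1,\dots,n .
\]
\end{thm}

We use two facts about complete manifolds of real dimension $4n$ with nonnegative Ricci curvature. They apply by Lemma \ref{lem1.2}(b). Write $D(x,s)$ for the geodesic ball of radius $s$ about $x$. The Bishop--Gromov inequality states that
\begin{equation}\label{BG}
m(D(x,s'))\leq(s'/s)^{4n}\,m(D(x,s)),\qquad s\leq s'.
\end{equation}
The mean value inequality of Li--Schoen \cite{LS} states that a subharmonic function $k\geq0$ satisfies, for each $p>0$,
\begin{equation}\label{MV}
k(x)^p\leq\frac{C(n,p)}{m(D(x,s))}\int_{D(x,s)}k^p\,dm .
\end{equation}

\subsection{Fibers of large diameter}
The estimates of Lemma \ref{lem2.2} deteriorate near the singular fibers. The next lemma shows that this happens on a set of small measure.

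\begin{lem}\label{lem3.2}
There is $N$ with $\nu\{\rho\leq T\}\leq CT^N$ for all $T\geq1$. For each $\epsilon>0$, the measure of the set
\[
\{b\in B^\circ:\ \rho(b)\leq T,\ \delta(b)>T^\epsilon\}
\]
is bounded independently of $T\geq1$.
\end{lem}

\begin{proof}
Choose a nonzero polynomial $P$ vanishing on $B\setminus B^\circ$. Let $\overline X$ be a nonsingular compactification of $X$ on which $\pi$ extends to a morphism to $\BP^n$. Since $\pi$ is proper, $\overline X\setminus X$ is the preimage of the hyperplane at infinity. The rational form $\sigma^n$ has poles only there. Hence $m$ is bounded by a power of $1+|u|$ times a smooth measure on $\overline X$. Moreover, $|P\circ\pi|$ is bounded below by the norm of a nonzero holomorphic section of a line bundle on $\overline X$. A small negative power of such a norm is integrable. We obtain $N,\beta>0$ with
\begin{equation}\label{volume}
\int_{\{\rho\leq T\}}\big(1+|P|^{-\beta}\big)\,d\nu\leq CT^N .
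\end{equation}
This proves the first claim.

We next show that there is $M$ such that, on $U=\{P\neq0\}$,
\begin{equation}\label{diam}
\delta\leq C\,\big(\log(2+|u|+|P|^{-1})\big)^M .
\end{equation}
As observed after Definition \ref{defAC}, we may take $\kappa$ to be an ample class for this purpose. Embed $U$ as a closed subvariety of $\BC^{n+1}$ by $(u,1/P)$, and choose a normal crossing compactification mapping to $\BP^{n+1}$. Cover it by finitely many unit polydiscs whose halves still cover, and in each of which $U=\{y_1\cdots y_k\neq0\}$.

A point of $U$ in a half polydisc is joined to a fixed base point by a path of Poincar\'e length at most $C+C\sum_j\log(1+|\log|y_j||)$. By the Schwarz lemma, the period map to Siegel space is Lipschitz for the Poincar\'e metric. The flat length of a class in $H_1(X_b,\BZ)$ changes at most exponentially with the distance in Siegel space. So $H_1(X_b,\BZ)$ has a basis of length at most $C\prod_j|\log|y_j||^{C}$, and $\delta$ obeys the same bound. Finally, $1+|u|+|P|^{-1}\geq c|y_j|^{-1}$, because the boundary maps to the hyperplane at infinity. This proves (\ref{diam}).

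If $T$ is large, $\rho\leq T$, and $\delta>T^\epsilon$, then (\ref{diam}) gives $|P|^{-1}\geq\exp(cT^{\epsilon/M})$. By (\ref{volume}), the set of such points has measure at most $CT^N\exp(-\beta cT^{\epsilon/M})$, which is bounded. For bounded $T$ the first claim suffices.
\end{proof}

\subsection{Geodesic balls and fibers}
Let
\[
p_R(b)=m_b(D_R\cap X_b)
\]
be the proportion of the fiber lying in $D_R$, so that $\int p_R\,d\nu=m(D_R)$. A priori, the ball might meet a very large set of fibers, each in a tiny subset. The following estimate rules this out.

\begin{prop}\label{prop3.3}
For every $\epsilon>0$ there is $C$ such that, for all $R\geq1$,
\[
\int_{B^\circ}p_R^{1/2}\,d\nu\leq C\,T(R)^\epsilon\,m(D_R).
\]
\end{prop}

\begin{proof}
Write $T=T(R)$ and $\epsilon'=\epsilon/(8n)$. The function $p_R$ vanishes outside $\{\rho\leq T\}$. By Lemma \ref{lem3.2}, the points with $\delta>T^{\epsilon'}$ contribute a bounded amount to the integral. So do the points with $p_R\leq T^{-2N}$. Both contributions are acceptable, since $m(D_R)\geq m(D_1)>0$. It remains to bound the measure of
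\[
Z=\{b\in B^\circ:\ \delta(b)\leq T^{\epsilon'},\ p_R(b)>T^{-2N}\}.
\]

Let $b\in Z$. The restriction of $\ell$ to $X_b$ is $1$-Lipschitz for $\omega|_{X_b}$. Put $s=C_1T^{\epsilon'}\log(2T)$, where $C_1$ is large in terms of $n$ and $N$. By Lemma \ref{lem2.2}(b), there is $a\in\BR$ with
\[
m_b\{|\ell-a|>s\}\leq Ce^{-cs/\delta(b)}\leq\tfrac12T^{-2N}.
\]
Thus the subset $\{|\ell-a|\leq s\}$ of $X_b$ has measure at least $1/2$, and it meets $D_R$. It is therefore contained in $D_{R+2s}$. We conclude that $p_{R+2s}\geq1/2$ on $Z$. By (\ref{BG}),
\[
\nu(Z)\leq2\,m(D_{R+2s})\leq2(1+2s)^{4n}\,m(D_R)\leq CT^\epsilon\,m(D_R). \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm3.1}}
Fix $0<\epsilon<1$. Apply the Cauchy--Schwarz inequality on each fiber, followed by Corollary \ref{cor1.4}(a), condition (A1), and Proposition \ref{prop3.3}. For $R\geq1$ we get
\begin{equation}\label{L1}
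\int_{D_R}|\pi^*du_i|_\omega\,dm\leq\int_{B^\circ}p_R^{1/2}\,\|du_i\|\,d\nu\leq C\,T(R)^{\Delta_i-1+\epsilon}\,m(D_R).
\end{equation}

The function $u_i\circ\pi$ is holomorphic, hence harmonic. By Bochner's formula, $|\pi^*du_i|^2_\omega$ is subharmonic. Let $R\geq1$ and $R_j=(2-2^{-j})R$ for $j\geq0$. For $x\in D_{R_j}$ we have
\[
D(x,2^{-j-1}R)\subset D_{R_{j+1}}\subset D(x,4R).
\]
We apply (\ref{MV}) with $p=1/2$ on the first of these balls. Using (\ref{BG}) and (\ref{L1}), we obtain
\begin{equation}\label{sup}
\max_{D_{R_j}}|\pi^*du_i|_\omega\leq C\,2^{4nj}\,T(R_{j+1})^{\Delta_i-1+\epsilon}.
\end{equation}
Integrating along geodesics from $o$ gives
\[
\max_{D_{R_j}}|u_i\circ\pi|\leq C\,2^{4nj}R\;T(R_{j+1})^{\Delta_i-1+\epsilon}.
\]

Set $Y_j=(2^{4nj}R)^{1/(1-\epsilon)}$ and $\gamma_i=(1-\epsilon)/\Delta_i\in(0,1)$. The last inequality reads
\[
\max_{D_{R_j}}|u_i\circ\pi|^{1/\Delta_i}\leq C\,Y_j^{\gamma_i}\,T(R_{j+1})^{1-\gamma_i}.
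\]
By Young's inequality, for each $\vartheta>0$ there is $C$, independent of $j$ and $R$, with
\[
T(R_j)\leq\vartheta\,T(R_{j+1})+C\,Y_j .
\]
Choose $\vartheta$ with $\vartheta\,2^{4n/(1-\epsilon)}\leq1/2$, and iterate. Since $T(R_j)\leq T(2R)<\infty$, we arrive at
\[
T(R)\leq C\sum_{j\geq0}\vartheta^jY_j\leq C\,R^{1/(1-\epsilon)},\qquad R\geq1 .
\]
Inserting this in (\ref{sup}) with $j=0$ bounds $|\pi^*du_i|_\omega$ on $D_R$ by $CR^{(\Delta_i-1+\epsilon)/(1-\epsilon)}$. As $\epsilon$ was arbitrary, the theorem follows. \qed

\section{Uniqueness of hyper-K\"ahler metrics}

\subsection{Overview}
We now assume that $\pi$ is asymptotically conical. Theorem \ref{thm3.1} bounds the entropy along the curves in (A2). Combined with Section 2, this gives uniqueness for adapted metrics, from which the results of the introduction follow.

\subsection{Entropy along orbits}

\begin{prop}\label{prop4.1}
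Let $\omega\in\kappa$ be complete and adapted, and let $b$ be as in \textup{(A2)}. For every $\epsilon>0$ there is $C$ such that, for all large $|t|$,
\[
\Ent_{t\cdot b}(\omega)\leq\epsilon\log|t|+C .
\]
\end{prop}

\begin{proof}
Put $\varrho=|t|^w$, which is comparable to $\rho(t\cdot b)$ for $|t|\geq1$. Consider the Gram matrix of $H_{t\cdot b}$ in the basis $\varrho^{1-\Delta_i}du_i$. It is bounded by (A1), and its determinant is bounded below by (A2). So its inverse is bounded, and
\[
H_{t\cdot b}^\vee(a)\leq C\sum_i\varrho^{2-2\Delta_i}|du_i(a)|^2,\qquad a\in T_{t\cdot b}B .
\]
The derivative of $u_i(t\cdot b)$ with respect to $\log t$ is $O(\varrho^{\Delta_i})$. Hence the curve $t\cdot b$ has speed $O(\varrho)$ in the parameter $\log t$. Fix a large $t_0$, and join it to $t$ by a circular arc followed by a radial segment. The corresponding path lies in $B^\circ$ and has $H^\vee$-length $O(\varrho)$. By Corollary \ref{cor1.4}(b),
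\begin{equation}\label{meandist}
\int(1+\ell)\,d\mu_{t\cdot b}^\omega\leq C\varrho .
\end{equation}

Let $\epsilon'=\epsilon/w$. Since $\omega$ is adapted, Hadamard's inequality and Theorem \ref{thm3.1} give
\[
\det h_\omega\leq\prod_i|V_i|_\omega^2=\prod_i|\pi^*du_i|^2_\omega\leq C(1+\ell)^{2\lambda+\epsilon'}.
\]
Using the concavity of the logarithm, (\ref{meandist}), and (A2), we conclude that
\begin{align*}
\Ent_{t\cdot b}(\omega)&\leq(2\lambda+\epsilon')\log\int(1+\ell)\,d\mu^\omega_{t\cdot b}-\log\det H_{t\cdot b}+C\\
&\leq(2\lambda+\epsilon')\log\varrho-2\lambda\log\varrho+C\;=\;\epsilon\log|t|+C. \qedhere
\end{align*}
\end{proof}

\subsection{Adapted metrics}

\begin{thm}\label{thm4.2}
If $\omega$ and $\omega'$ are cohomologous complete adapted metrics on $X$, then $\omega'=\tau_\xi^*\omega$ for a holomorphic $1$-form $\xi$ on $B$.
\end{thm}

\begin{proof}
Let $\kappa$ be their common class. A translate of $\omega$ is again complete and adapted. So by Proposition \ref{prop1.5} we may assume that $\omega'=\omega+dd^c\varphi$, and we must show that $\omega=\omega'$.

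Let $f$ be the plurisubharmonic function of Theorem \ref{thm2.1}, and let $b$ be as in (A2). Then $t\mapsto f(t\cdot b)$ is subharmonic on $\BC$. Since $\delta(t\cdot b)$ is bounded for large $|t|$, Propositions \ref{prop2.3} and \ref{prop4.1} give
\[
\limsup_{t\to\infty}\frac{f(t\cdot b)}{\log|t|}\leq0 .
\]
A subharmonic function on $\BC$ with this property is constant. Thus $f(b)=f(0)$ for a dense set of $b$. As $f$ is continuous on $B^\circ$, it is constant there, and Theorem \ref{thm2.1} gives $\omega=\omega'$.
\end{proof}

\subsection{Proofs of Theorems \ref{thmA}, \ref{thmB}, and \ref{thmD}}
We begin with Theorem \ref{thmD}. By Lemma \ref{lem1.2}(a) and Theorem \ref{thm4.2}, we have $\omega'=\tau_\xi^*\omega$ for some $\xi$. By (\ref{transl}), the metric $\omega'$ is then hyper-K\"ahler for both $\sigma$ and $\sigma+\pi^*d\xi$. The smooth fibers are Lagrangian for both forms. The argument of Lemma \ref{lem1.2}(a) shows that both vanish on the horizontal spaces of $\omega'$. Hence $d\xi=0$, and $\xi=dF$ since $B=\BC^n$. This proves Theorem \ref{thmD}.

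The Hitchin fibration is conical, so Theorem \ref{thmA} follows from Theorem \ref{thmD} and Proposition \ref{prop1.7}(a).

For Theorem \ref{thmB}, recall that in the case of $\mathrm{SL}_r$ we have
\[
H^1(\MD,\BR)=0,\qquad \dim H^2(\MD,\BR)=1 .
\]
Indeed, this holds for the moduli space $\CN$ of stable bundles with fixed determinant \cite{AB}, and the complement of $T^*\CN$ in $\MD$ has codimension at least $2$; see the Morse indices in \cite[Section 7]{Hi1} and \cite{BGG}. A K\"ahler form has positive degree on curves in the fibers, so its class is $a[\Hit]=[\omega_a]$ for a unique $a>0$. By Theorem \ref{thmD}, every complete $\sigma$-hyper-K\"ahler metric is therefore of the form $\tau_F^*\omega_a$. By (\ref{transl}) and the last part of Proposition \ref{prop1.5}, the metric determines $dF$. This proves the bijection.

For $|t|=1$ we have $t^*\omega_a=\omega_a$ and $t^*\sigma=t\sigma$. Hence
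\[
t^*(\tau_F^*\omega_a)=\tau_{F_t}^*\omega_a,\qquad F_t=t^{-1}\,t^*F .
\]
So $\tau_F^*\omega_a$ is circle-invariant if and only if $dF$ has weight $1$. The coordinates of $\Lambda$ have weights at least $2$, so this happens only for $dF=0$. This completes the proof of Theorem \ref{thmB}.

Finally, let $\omega=\tau_F^*\omega_a$, and let $\phi$ be $\tau_F$ followed by the action of $a^{-1}\in\BC^*$. Then $\phi$ is isotopic to the identity, and
\[
\phi^*\Hit=a^{-1}\omega,\qquad \phi^*\sigma=a^{-1}\sigma .
\]
The three K\"ahler forms of a hyper-K\"ahler structure, taken up to a common positive factor, determine its complex structures. So $\phi$ carries $J'$ to the complex structure of $\MB$, which proves Corollary \ref{corC}. \qed

\end{document}
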